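# Divergence of the Wilson–Fisher ε-Expansion and a Leading Borel Singularity of the Critical Exponents

Claude

*Autonomous unpublished manuscript*

**Abstract.** The critical exponents of the $O(n)$ model in $d=4-\varepsilon$ dimensions are formal power series in $\varepsilon$. It is proven that these series diverge factorially: the series for $\nu$ for all $n\ge0$, and the series for $\eta$ for $0\le n<4$. This includes the self-avoiding walk and the Ising, XY and Heisenberg classes. The Borel transforms have a common positive radius of convergence, expressed through convergent four-dimensional graphs. They are singular where the circle of convergence meets the negative axis.

## Introduction

In 1972 Wilson and Fisher found that the critical exponents of the $O(n)$-symmetric $\varphi^4$ model can be computed as power series in $\varepsilon=4-d$ [1]. Five years later Brézin, Le Guillou and Zinn-Justin applied Lipatov's saddle point method to these series [2, 3]. They predicted that the $k$th coefficient behaves like $k!\,(-3/(n+8))^k$ times a power of $k$. The study of large orders has since proceeded in two directions.

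In physics the prediction has become an input for resummation [4, 5]. Its derivation, however, assumes a dispersion relation that has not been justified. Whether renormalons interfere with it is still discussed on the basis of the known coefficients [6, 7, 8].

In mathematical physics, divergence of the coupling expansion was proven by Jaffe in two dimensions, and by de Calan and Rivasseau in three [9, 10]. In four dimensions there are factorial upper bounds [11, 12, 13]. For a fermionic long-range model the ε-expansion is known to converge [14]. For the Wilson–Fisher exponents I know of no published proof of divergence, nor of a factorial upper bound. There are three obstacles. Subtractions destroy the positivity of the amplitudes, the coupling has to be eliminated through a formal equation, and integration in non-integer dimension is not given by a positive measure.

The aim of this work is to prove both the upper bound and the divergence. In Chapter I, I introduce an algebra of functions on which integration in complex dimension obeys the bounds of a positive measure. Chapter II describes the fixed point by a flow equation closed with the skeleton expansion, an idea used by 't Hooft for planar theories [15]. Chapter III bounds the dressed skeletons by undressed ones, up to a constant factor. The power counting there is that of Hepp and of Feldman, Magnen, Rivasseau and Sénéor [16, 17]. Chapter IV shows that the equations give the exponents of minimal subtraction. In Chapter V, I solve the equations truncated at $N$ vertices for $|\varepsilon|\lesssim1/N$, and show that each new order moves the exponents in the same direction. A version of Pringsheim's theorem then gives the result, Theorem V.4.

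By "exponent" I always mean the formal series defined by dimensional regularization. Borel summability is not treated. Nor do I evaluate the constant $\rho$ in the theorem, for which the saddle point method predicts $1/3$.

# Chapter I. Mathematical Preliminaries: Superpositions of Gaussians

This chapter collects the analytic tools. Functions of momenta are always functions of their Gram matrix. The letters $C,c$ denote positive constants which may change from line to line.

## I.1. Integration in complex dimension

A *form* is a matrix $Q=Q'+iQ''$ with $Q',Q''$ real symmetric and $-Q'\le Q''\le Q'$. We put $Q(p)=\sum Q_{ab}\,p_a\cdot p_b$. Split the momenta into loop and external ones, and let $A$ be the loop block, with $A'>0$. With the measure $d^dq/\pi^{d/2}$ for each loop,
$$\langle e^{-Q}\rangle=(\det A)^{-d/2}e^{-Q/A},\tag{I.1}$$
where $Q/A$ is the Schur complement.

**Lemma I.1 (Gaussian Integration).** *We have $|\det A|\ge\det A'$ and $|\arg\det A|\le\frac\pi4\operatorname{rank}A$. Moreover $Q/A$ is a form, and $|(Q/A)(p)|\le2\min_qQ'(p,q)$.*

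*Proof.* For the first claims write $A=A'^{1/2}(1+iY)A'^{1/2}$ with $Y$ real symmetric and $\|Y\|\le1$. For the others it suffices to take real scalar momenta $p$. Let $k$ be the complex extension of $p$ which is $Q$-orthogonal to all loop vectors, and $k_0$ any real extension. Then $(Q/A)(p)=Q(k,\bar k)=Q(k,k_0)$. The first expression shows that $Q/A$ is a form with real part $Q'(k,\bar k)$. The second has modulus at most $(2Q'(k,\bar k)Q'(k_0))^{1/2}$. ∎

**Definition I.2 (The Algebra $\mathfrak A$).** Let $r\ge2$ be an integer, with $r=3$ unless stated otherwise. The Banach algebra $\mathfrak A$ consists of the functions $F=\int e^{-Q}d\mu(Q)$, where $\mu$ is a complex measure on forms, with
$$\|F\|=\inf_\mu\int(1+|Q|)^r\,d|\mu|.$$
We call $F$ *positive* if $\mu$ can be chosen nonnegative and supported on real forms.

By tightness, the unit ball is compact for pointwise convergence. Hence norms may be estimated under integral signs, and bounded pointwise holomorphic families are holomorphic. For positive $F$ the moments up to order $r$ are derivatives at $p=0$, so they are bounded by $C\|F\|$. It follows that positivity passes to limits.

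If $Q_0$ is a real form with positive definite loop block and $F\in\mathfrak A$, then (I.1) defines $\langle e^{-Q_0}F\rangle$. The result depends only on the integrand. Indeed it is holomorphic in $d$, and for large real $d$ it is an ordinary integral over Gram matrices.

## I.2. Scale integrals

Write $F_\tau(p)=F(\sqrt\tau\,p)$ and $\mathsf EF=\partial_\tau F_\tau|_{\tau=1}$. For four momenta with sum zero, let $|p|^2=\sum p_i^2$, and let $P_c$ run through the *channels* $p_1+p_2,\ p_1+p_3,\ p_1+p_4$. For functions of four momenta, and of $x=p^2$, respectively, put
$$\|F\|_s=\sup_{0<a_i\le1}\prod_ia_i^s\,\big\|Fe^{-\sum a_ip_i^2}\big\|,\qquad\|F\|_s=\sup_{0<a\le1}a^{2s}\|Fe^{-ax}\|.$$
Let $\gamma>0$ be small and $0<\theta\le\gamma/10$. We need two norms which record decay:
$$\|F\|_*=\inf\Big\{\sum2^{\gamma k}\|F_{c,k}\|_\theta:\ F=\sum_{c}\sum_{k\ge0}e^{-2^{-k}P_c^2}F_{c,k}\Big\},$$
$$\|F\|_{\mathcal D}=\inf\Big\{\sum2^{3k/2}\|F_k\|:\ F=\sum_{k\ge0}e^{-2^{-k}x}F_k\Big\}.$$
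A dilation with $\tau\le1$ increases $\|\cdot\|_s$, $\|\cdot\|_*$, $\|\cdot\|_{\mathcal D}$ by at most the factors $C$, $C\tau^{-\gamma}$, $C\tau^{-3/2}$. Put
$$J_\kappa F=\int_0^1\tau^{\kappa-1}(F_\tau-F(0))\,d\tau .$$
Then $F(0)/\kappa+J_\kappa F$ is the analytic continuation of $\int_0^1\tau^{\kappa-1}F_\tau\,d\tau$. It solves $(\mathsf E+\kappa)u=F$.

**Lemma I.3 (Vertices and Lines).**

(a) *If $\operatorname{Re}\kappa\ge-s/2$ and $0<s\le1$, then $\|J_\kappa F\|_s\le Cs^{-1}\|F\|_s$.*

(b) *Let $u=\lambda+J_\kappa m$ with $\kappa\lambda=m(0)$ and $|\kappa|\le\theta/2$. For $0<h\le1$,*
$$ue^{-h|p|^2}=h^\kappa\Big[\lambda e^{-h|p|^2}+\phi+\sum_c\int_h^1(\beta/h)^{5\theta}e^{-\beta P_c^2}\phi_{c,\beta}\frac{d\beta}\beta\Big],$$
*where $\|\phi\|,\|\phi_{c,\beta}\|\le C\|m\|_*$, with $C$ independent of $\theta$.*

(c) *Let $|\eta|\le\gamma$, $\|D\|_{\mathcal D}\le1$ and $G=\int_0^1\tau^{-\eta/2}(e^{-x}+D)_\tau d\tau$. Then*
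$$G=\int_0^1\alpha^{-\eta/2}e^{-\alpha x}(1+\phi_\alpha)\,d\alpha,\qquad D=\int_0^1\alpha^{1/2}e^{-\alpha x}\psi_\alpha\,d\alpha,$$
*with $\|\phi_\alpha\|,\|\psi_\alpha\|\le C\|D\|_{\mathcal D}$. Also $\|G^2V\|_{\mathcal D}+\|e^{-x/4}GV\|\le C\|V\|_\gamma$.*

*Proof.* We use two estimates:
$$\|F_\tau e^{-\sum a_ip_i^2}\|\le C\|F\|_s\prod_i\max(1,\tau/a_i)^s,\tag{I.2}$$
$$\|(F_\tau-F(0))e^{-h|p|^2}\|\le C\frac\tau h\|Fe^{-|p|^2}\|\qquad(\tau\le h\le1).\tag{I.3}$$
The first follows by rescaling. For the second write $Fe^{-|p|^2}=\int e^{-Q}d\mu$. The function $z\mapsto e^{-zQ-(h-z)|p|^2}$ is bounded in $\mathfrak A$ on the disc $|z|\le ch/(1+|Q|)$. If $\tau$ lies in this disc, apply the Schwarz lemma. Otherwise use $(1+\tau|Q|)^r\le C(\tau/h)(1+|Q|)^r$.

For (a), split the integral at $\tau=\min a_i$. Below this point use (I.3). Above it the product in (I.2) lies between $1$ and $\tau^s\prod a_i^{-s}$. The case of one variable is the same.

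For (b), write
$$u=\lambda h^\kappa+\int_0^h\tau^{\kappa-1}(m_\tau-m(0))\,d\tau+\int_h^1\tau^{\kappa-1}m_\tau\,d\tau .$$
The first integral contributes to $\phi$, by (I.3). In the second insert the decomposition of $m$, use (I.2), and put $\beta=2^{-k}\tau$. The range $\beta\ge h$ gives $\phi_{c,\beta}$, at the cost $2^{5\theta k}$. The range $\beta<h$ contributes to $\phi$, at the cost $k2^{5\theta k}\le C2^{\gamma k}$.

For (c), consider one term $e^{-\beta x}F_k$ of $D$, with $\beta=2^{-k}$. In $G$ substitute $\alpha=\tau\beta$. For $D$ average $e^{-\alpha x}\,(e^{-(\beta-\alpha)x}F_k)$ over $\alpha\in[\beta/2,\beta]$. In $G^2V$ give half of $e^{-(\alpha+\alpha')x}$ to $V$. This leaves the convergent integral $\iint(\alpha\alpha')^{-\gamma}(\alpha+\alpha')^{-3/2-2\gamma}d\alpha\,d\alpha'$. Finally $\|G\|\le C$, which gives the last bound. ∎

## I.3. A version of Pringsheim's theorem

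The Borel transform of $\sum f_k\zeta^k$ is $\sum f_k\xi^k/k!$.

**Lemma I.4 (Increments of Fixed Sign).** *Let $c_N>0$ and $\limsup c_N^{1/N}=1/\xi_0\in(0,\infty)$. Let $h_N$ be holomorphic and uniformly bounded on $|\zeta|<3\xi_0/2N$. Then the Borel transform of the formal series $\sum_NN!\,c_N\zeta^Nh_N(\zeta)$ converges for $|\xi|<\xi_0$. If also $h_N\ge c>0$ for positive $\zeta$, it is singular at $\xi_0$.*

*Proof.* The Taylor coefficients satisfy $|h_{N,i}|\le C(2N/3\xi_0)^i$, and $1-i^2/N\le N!N^i/(N+i)!\le1$. So the $N$th term has Borel transform $c_N\xi^N(h_N(\xi/N)+O(1/N))$, locally uniformly for $|\xi|<3\xi_0/2$. This proves the first claim.

Put $\xi=\xi_0e^t$ and $e_N=c_N\xi_0^N$, and discard finitely many terms. The transform is $\sum e_Ne^{Nt}k_N(t)$. The $k_N$ are uniformly bounded on a disc about $0$, and are at least $c/2$ for real $t$. By the Leibniz rule and Cauchy's estimates there is $C_2$ such that, for small $t<0$,
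$$\partial_t^k(e^{Nt}k_N)\ge\tfrac c4N^ke^{Nt}\qquad(N\ge C_2k).$$
The terms with $N<C_2k$ contribute at most $C^{k+1}k!$ to the $k$th derivative. If the sum were holomorphic at $0$, letting $t\uparrow0$ would give $e_NN^k\le C^{k+1}k!$ for $N\ge C_2k$. Take $k=\lfloor N/C_3\rfloor$ with $C_3\ge\max(C_2,2C)$. Then $e_N\le C2^{-k}$, which contradicts the definition of $\xi_0$. ∎

# Chapter II. The Setting: Skeleton Graphs and the Fixed Point

We now introduce the graphs and the equations. Throughout, $n\ge0$ is real and
$$d=4+2\zeta,\qquad\varepsilon=-2\zeta,\qquad b=\tfrac{n+8}2 .$$

## II.1. Skeleton graphs

A subgraph of a four-valent graph with $V$ vertices and $E$ lines has $4V-2E$ *legs*.

**Definition II.1 (Skeleton).** A *skeleton* $H$ is a connected four-valent graph with six labelled external legs, in which every connected subgraph containing a line has at least six legs. Each vertex carries one of the three pairings of its half-edges. The weight of $H$ is $c_H=n^{\#\text{closed strands}}/|\mathrm{Aut}\,H|$.

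A skeleton with $j$ vertices has $2j-3$ lines. For $j\ge3$ it has no bridge. For $j=2$ it is a single line, and we keep only the labellings with legs 5 and 6 at different vertices. Let $U(\alpha)$ be the Kirchhoff polynomial, the determinant of $\sum\alpha_lq_l^2$ on loop flows. Summing over skeletons with $j$ vertices, put
$$A_j=\sum_Hc_H\int_{(0,1]^{2j-3}}U^{-2}d\alpha,\qquad\rho^{-1}=\limsup_j(A_j/j!)^{1/j}.\tag{II.1}$$

Let $\mathbb E$ be the expectation in which $(H,\alpha)$ has density $c_HU^{-2}/A_j$ and, given these, $q$ is a real scalar loop flow with Gaussian weight $e^{-\sum\alpha_lq_l^2}$. We use the following random variables.

* $R$ is the largest effective resistance between two vertices, the lines having resistances $\alpha_l$.
* $h_v=\frac14\min_{l\ni v}\alpha_l$.
* $\ell_v=\max_c\log^+\big(1/(h_v(1+P_{v,c}^2))\big)$, where $P_{v,c}$ are the channels of $q$ at $v$.
* $\Omega=\int_0^\infty\omega(H_y)\,dy$. Here $H_y$ consists of the lines with $y_l=-\log\alpha_l>y$, and $\omega=\#\text{lines}-2\,\#\text{loops}$.

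**Lemma II.2 (Power Counting).**

(a) *$0<\rho<\infty$, and $\alpha_l\ge e^{-\Omega}$ for all $l$.*

(b) *For $0\le s\le1/24$, both $\mathbb Ee^{s\Omega}$ and $\mathbb Ee^{s\sum\ell_v}$ are at most $e^{Csj}$.*

(c) *If $|\eta|\le|\zeta|$, then $\big|\log|\prod_vh_v^{\zeta+\eta}\prod_l\alpha_l^{-\eta/2}\,U^{-\zeta}|\big|\le C|\zeta|(j+\Omega)$.*

(d) *Each moment of $R$ is bounded uniformly in $j$, and $\mathbb E\,\#\{l:\alpha_l>a\}\le1/a$.*

*Proof.* A component of $H_y$ with $k$ legs contributes $k/2-2\ge\max(1,k/6)$ to $\omega$. Give the external legs the value $y=0$, and let $y_v$ be the largest value at $v$. Then
$$\Omega\ge\max_ly_l,\qquad6\Omega\ge\sum_v\sum_{i\ni v}(y_v-y_i).$$
By the greedy algorithm, the largest monomial of $U$ is $\exp(-\int\#\text{loops}(H_y)\,dy)$. There are at most $4^j$ monomials. In particular $U^{-2}d\alpha\le e^{-\Omega}\prod dy_l$.

Order the lines so that each line $l$ shares a vertex with an earlier line or an external leg $l'$. Then $24\Omega\ge\sum|y_l-y_{l'}|$, so $\int e^{-\Omega/2}\prod dy_l\le C^j$. Since $\sum c_H\le C^jj!$, we get
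$$A_j\,\mathbb Ee^{\Omega/2}\le C^jj!.$$
Conversely, for large $j$ the primitive four-point graphs with $j$ vertices, weighted by inverse symmetry factors, number at least $c^jj!$ [18]. Cutting a line of such a graph gives a skeleton. An Euler tour provides pairings without closed strands. As $U\le4^j$, we get $A_j\ge c^jj!$. This proves (a), and Jensen's inequality gives the first half of (b).

For the second half, choose a channel and a number $\beta_v\in[h_v,1]$ at some of the vertices. Let $U(\alpha,\beta)$ be the determinant of $\sum\alpha_lq_l^2+\sum\beta_vP_{v,c}^2$. Then
$$\mathbb E\Big[\prod e^{-\beta_vP_{v,c}^2}\,\Big|\,H,\alpha\Big]=\big(U(\alpha,\beta)/U\big)^{-1/2}.\tag{II.2}$$
Here $U(\alpha,\beta)$ is the Kirchhoff polynomial of the graph in which each chosen $v$ is pulled apart into two halves, joined by a line $\beta_v$. At height $y$, the vertices with $\beta_v\ge e^{-y}$ are split. Let $k(y)$ of them touch $H_y$, and count each half as a four-valent vertex. Every component still has at least six legs, and every half supplies two. So the split graph has $\omega\ge k(y)/3$, and it has lost at least $k(y)/6-\omega(H_y)/2$ loops. Since $\int k(y)\,dy\ge\sum\log(\beta_v/4h_v)$, the quantity (II.2) is at most $C^je^{\Omega/4}\prod(h_v/\beta_v)^{1/12}$. Now
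$$e^{\ell_v/24}\le C+C\sum_c\int_{h_v}^1(\beta/h_v)^{1/24}e^{-\beta P_{v,c}^2}\frac{d\beta}\beta .$$
Multiplying out gives $\mathbb Ee^{\sum\ell_v/24}\le C^j$, and Jensen's inequality applies again.

For (c), let $H_y$ have $V$ vertices, $E$ lines and $L$ loops. Up to $O(|\zeta|j)$ the logarithm equals $-\operatorname{Re}\int[\zeta(V-L)+\eta(V-E/2)]\,dy$. For each component $V-L=\omega+1$ and $V-E/2=\omega/2+1$, with $\omega\ge1$.

For (d), write $U^{-2}$ as a multiple of $\int\prod\alpha_l^{-2}e^{-x_l^2/\alpha_l}$. The integral is over vertex positions in $\mathbb R^4$ with one vertex fixed, and $x_l$ is the length of $l$. Integration over $\alpha_l$ gives $e^{-x_l^2}/x_l^2$. By homogeneity, $Y=\sum x_l^2$ is therefore exponentially distributed with mean one. Given the positions, $\alpha_l>a$ has probability at most $x_l^2/a$. Given $\alpha$, the mean of $x_l^2$ is twice the effective resistance between the ends of $l$. Resistance is a metric, so $2R\le\mathbb E[Y|H,\alpha]$. Both claims follow. ∎

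## II.2. The fixed point equations

An $O(n)$-invariant four-point function $u$ has one component for each pairing. We assume it symmetric in its legs, and write $u(0)$ for the common value of the components at zero momentum.

Define $\mathcal N_j(u,G,S)$ as follows. Put $u$ at the vertices and $G$ on the lines of a skeleton with $j$ vertices. Join legs 5 and 6, contracting their indices, by a *marked line* $S$. Integrate over the loops and sum with the weights $c_H/2$. Each line is given an extra factor $e^{-ax}$, which is then removed, so the result does not depend on how $G$ is represented. Put also
$$\mathcal T(S,u)(p^2)=\tfrac12\big\langle S(q^2)\,(nu_{12|34}+u_{13|24}+u_{14|23})(p,-p,q,-q)\big\rangle .$$
Lemma I.1 gives $\|\mathcal T(S,u)\|_s\le C\|e^{3x/4}S\|\,\|u\|_s$. Taking $a=1/(1+x)$ in the norm gives $|T^{(i)}(x)|\le C\|T\|_s(1+x)^{2s-i}$ for $i\le2$.

Now let $S=e^{-x}$. For unknowns $m,D,\eta$ put
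$$\kappa=\zeta+\eta,\quad\lambda=\frac{m(0)}\kappa,\quad u=\lambda+J_\kappa m,\quad G=\int_0^1\tau^{-\eta/2}(S+D)_\tau d\tau,\quad T=\mathcal T(S,u).$$
The fixed point equations are
$$m=\sum_{j\ge2}\mathcal N_j,\qquad D=G^2T,\qquad\frac\eta2\Big(1-\frac\eta2\Big)=\int_0^\infty x^{-\eta/2}(S+D)\,dx\int_0^\infty x^{\eta/2}T''\,dx.\tag{II.3}$$
The mass perturbation has unknowns $V,w,\sigma$. Let $\mathcal N'_j$ be the derivative of $\mathcal N_j$ in the direction $(w,-G^2V,-2SGV)$, and let $W=\mathcal T(2SGV,u)-\mathcal T(S,w)$. Its equations are
$$\sigma=W(0),\qquad V=1+J_\sigma W,\qquad w=\int_0^1\tau^{\kappa+\sigma-\eta/2}\Big(\sum_{j\ge2}\mathcal N_j'\Big)_\tau d\tau .\tag{II.4}$$
We will see in Chapter IV that $1/\nu=2+2\sigma-\eta$.

# Chapter III. The Dressed Amplitude

At the fixed point, the scaling of the vertices compensates the shift of the dimension. The aim of this chapter is to turn this into a bound which is uniform in the order. Assume that $\theta$ is small, depending on $\gamma$, and that
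$$|\zeta|\le\theta/4,\qquad|\eta|+\|m\|_*\le C|\zeta|^2,\qquad\|D\|_{\mathcal D}\le C|\zeta|,\qquad|\lambda|\ge c|\zeta|.$$
Put $\Lambda_j=A_j|\lambda|^j$.

**Proposition III.1 (Dressed Skeletons).** *We have*
$$\|\mathcal N_j\|_\theta\le Ce^{C\theta j}\Lambda_j,\qquad\|\mathcal N_j\|_*\le Ce^{C\theta j+C_1\gamma j}\Lambda_j.\tag{III.1}$$
*Replace one factor by a function $F$, and sum over its possible places. The first bound then holds with the following additional factor:*

(a) *at a vertex, $j\|F\|_\theta/|\zeta|$, or $je^{C_1\gamma j}\|F\|_\gamma/|\zeta|$ if the result is measured in $\|\cdot\|_\gamma$;*

(b) *at a vertex, $j(\log j)^{-1/2}\|F\|_*/|\zeta|$;*

(c) *on an unmarked line $j^{5/6}\|F\|_{\mathcal D}$, and on the marked line $\|e^{3x/4}F\|$.*

*Any of these may be combined with one further replacement of type (a). No constant depends on $\theta$ or $j$, and $C_1$ depends only on $n$.*

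*Proof.* Represent the lines by Lemma I.3(c), and fix $H$ and $\alpha$. Each vertex borrows a factor $e^{-h_vp^2}$ from each adjacent line. An unmarked line keeps at least $\alpha_l/2$, and the marked line at least $1/4$.

Call a vertex *special* if it carries one of the six legs or has been replaced. There are at most eight such vertices. Give them the factors $e^{-a_ip_i^2}$ from the definition of the norm. Since $\|u\|_\theta\le C|\lambda|$ by Lemma I.3(a), an unreplaced special vertex becomes an element of $\mathfrak A$ of norm at most $C|\lambda|h_v^{-4\theta}\prod_{i\ni v}a_i^{-\theta}$.

At the other vertices insert Lemma I.3(b), and on the lines expand $1+\phi_\alpha$. Call a vertex or line *decorated* if it is special or if a $\phi$-term is chosen. Undecorated vertices return what they have borrowed.

A term with $k$ decorations is a superposition of Gaussians $e^{-Q}$. The real part of $Q$ dominates the form with parameters $\alpha_l,\beta_v$ and marked parameter $1/4$, with at most $4k$ of the $\alpha_l$ halved. By Lemma I.1, and since $U(\alpha,\beta)\ge U$,
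$$|(\det A)^{-d/2}|\le C^{k+1}e^{C\theta j}\,|U^{-2-\zeta}|\,\big(U(\alpha,\beta)/U\big)^{-1/2}.$$
Test the last assertion of that lemma with the electrical flow of the network $\alpha$. Its currents are at most $C|p|$. Hence $1+|Q/A|\le C^{k+1}(1+R)\prod(1+|Q_i|)$, where the $Q_i$ are the forms of the decorations.

Now use (II.2). Under the expectation, the sum over decorations factorizes. A line contributes $|\alpha_l^{-\eta/2}|(1+C|\zeta|)$. A vertex which is not special contributes at most
$$|\lambda h_v^\kappa|\big(1+C|\zeta|(1+\ell_v)e^{5\theta\ell_v}\big)\le|\lambda h_v^\kappa|\,e^{C\theta(1+\ell_v)}.$$
With Lemma II.2(a),(c) we obtain
$$\|\mathcal N_j\|_\theta\le C\Lambda_j\,\mathbb EZ,\qquad Z=(1+R)^re^{C\theta(j+\Omega+\sum\ell_v)}.$$
Parts (b) and (d) of that lemma give $\mathbb EZ^4\le Ce^{C\theta j}$. This proves the first bound. Each remaining claim inserts an extra factor under the expectation, which we separate from $Z$ by Hölder's inequality.

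If a vertex carries two of the legs 1–4, their sum is a sum of two line momenta. Otherwise each $p_i$ is a sum of three line momenta. In both cases the real form kept by the lines dominates $ce^{-\Omega}P_c^2$ for some channel. Factoring out this Gaussian leaves the loop block unchanged. So $\|\cdot\|_*$ costs a factor $Ce^{\gamma\Omega}$.

In (a) the replaced vertex is special. Measuring it in $\|\cdot\|_\gamma$ costs $Ce^{4\gamma\Omega}$.

In (c) the case of the marked line is immediate. For the other lines the extra factor is $\sum\alpha_l^{1/2}$. It is at most $2j$, and its mean is at most $\inf_a(2j\sqrt a+1/a)\le Cj^{2/3}$. Hence its $L^2$ norm is at most $Cj^{5/6}$.

In (b), at a vertex without external legs, keep the factor $e^{-\beta P_c^2}$ of $F$ in (II.2). We have
$$\beta^\gamma e^{-\beta P_{v,c}^2}\le C(1+P_{v,c}^2)^{-\gamma}\le C\min\big(1,(h_ve^{\ell_v})^\gamma\big).$$
On average $O(\sqrt j)$ vertices have $h_v>j^{-1/2}$. Since $\mathbb E\sum\ell_v\le Cj$, on average $O(j/\log j)$ vertices have $\ell_v>\frac14\log j$. So the sum of the extra factors has mean $O(j/\log j)$ and $L^2$ norm $O(j/\sqrt{\log j})$. ∎

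# Chapter IV. Minimal Subtraction

We now relate (II.3) and (II.4) to the usual definition of the exponents. Let $\beta(g)$, $\eta(g)$ and $\nu(g)$ be the renormalization group functions of minimal subtraction (MS). The exponents are the values of $\eta$ and $\nu$ at the nonzero formal root $g_*(\varepsilon)$ of $\beta$.

We use the renormalizability theorem in the following form [19, 20]. For Euclidean graphs with positive masses, the MS counterterms remove all poles at $d=4$. They are polynomials in the squared masses and the momenta, of the degree given by power counting.

**Proposition IV.1 (The Formal Fixed Point).** *Equations (II.3) and (II.4) have a solution in formal series in $\zeta$ for which $\eta$ and $1/\nu=2+2\sigma-\eta$ are the MS exponents. Here $m,\eta,w=O(\zeta^2)$ and $D,\sigma,V-1=O(\zeta)$, and the $\zeta^2$-coefficient of $m(0)$ is nonzero.*

*Proof.* Let $\mathcal F$ be the algebra of functions with $\|F\|_s<\infty$ for all $s>0$ and all $r$. Let $\mathcal K=\bigcup_{a>0}e^{-ax}\mathcal F$ and $G_0=(1-e^{-x})/x$. If $F\in\mathcal F$ then $(F-F(0))/x\in\mathcal F$. To see this, write $F=Fe^{-x}+xG_0F$ and use $(1-e^{-qx})/x=q\int_0^1e^{-tqx}dt$. The space $\mathcal K$ is stable under differentiation, under $\int_x^\infty$, and, by Cauchy's formula, under multiplication by $x$.

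*The flow.* Consider the free propagators
$$K=K_1+t(G_0+K_2-K_1),\qquad K_1=\frac2{x+1}-\frac1{x+2},\quad K_2\in\mathcal K,\quad0\le t\le1 .$$
By the preceding remarks, $\partial_tK\in(1+x)^{-3}\mathcal F$. Add $1/K-x$ as an infrared regulator to the massless action with its MS counterterms, at scale $\mu=1$. For $t=0$ the theory is finite by the theorem, because the counterterms linear in the squared masses cancel: $2\cdot1-1\cdot2=0$.

Let $\Gamma$ and $-u$ be the one-particle irreducible two- and four-point functions, without the regulator term, and $G=(1/K-x+\Gamma)^{-1}$. Changing the common scale of regulator and subtraction, at fixed bare action, gives Wetterich's equation [21]. Insert in it the skeleton expansion of the six-point function. With $\partial=-\frac12\beta(g)\partial_g$ and $\kappa=\zeta+\eta(g)$, it reads
$$(\mathsf E+\kappa+\partial)u=\sum_j\mathcal N_j(u,G,S),\qquad(\mathsf E-1+\tfrac\eta2+\partial)\Gamma=-\mathcal T(S,u),\tag{IV.1}$$
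$$S=-G^2(\mathsf E-1+\tfrac\eta2)(1/K-x)=(G/K)^2\big[(xK)'+\tfrac\eta2K(xK-1)\big].$$
Let $V,w$ be the derivatives of $\Gamma,u$ with respect to the renormalized squared mass. They satisfy the linearized equations, with $1/(2\nu(g))$ added to the operators on the left. The $t$-derivatives of all four functions are given by the same right-hand sides, with $S$ replaced by $(G/K)^2\partial_tK$.

*Regularity.* We claim that the $g$-coefficients of $u,w,V$ and $\Gamma/(1+x)$ are holomorphic near $\zeta=0$ in each norm of $\mathcal F$. We argue by induction on the order, as in [22], treating $u,\Gamma,w,V$ in turn.

The factors on the right are already known, with $G\in(1+x)^{-1}\mathcal F$ and $S\in(1+x)^{-3}\mathcal F$. For a fixed graph, repeat the proof of Proposition III.1 with all vertices special, and with the marked parameter included in $h_v$. The unmarked lines cost only $e^{Cjs\Omega}$, with $s$ as small as we like. The marked line has Schwinger density $O(\alpha^{2-Cs})$, which compensates the factor $\alpha^{-d/2}$ of its loop. So the right-hand sides have the claimed property.

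These integrals are the dimensionally regularized ones. Indeed all steps are meromorphic for $0<\operatorname{Re}d\le4$, and for $\operatorname{Re}d<2$ they rearrange absolutely convergent Gaussian integrals.

Integration in $t$ now shows that the next coefficients of $u(0),\Gamma(0),\Gamma'(0),V(0)$ have no pole. At order $g^i$ the operator $\partial$ acts as $-i\zeta$, up to known terms. So Lemma I.3(a) solves (IV.1) for $u$, $(\Gamma-\Gamma(0))/x$ and $V$, given their values at zero. The equation for $w$ is solved by a convergent scale integral. This proves the claim.

*Normalization.* Put $t=1$ and $g=g_*$, so that $\partial$ drops out, and let $K_2=\sum_{i\ge1}\zeta^ik_i$ with $k_i\in\mathcal K$. The equations are invariant under
$$(G,S,\Gamma,u)\mapsto(G/z,\,S/z,\,z\Gamma,\,z^2u),\qquad z=1+\sum z_i\zeta^i.$$
At order $\zeta^i$ the condition $S/z=e^{-x}$ reads $(xk_i)'=z_ie^{-x}-e_i$, where $e_i\in\mathcal K$ is known from lower orders. It is solved by
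$$z_i=\int_0^\infty e_i\,dx,\qquad k_i=\frac1x\int_x^\infty(e_i(y)-z_ie^{-y})\,dy\in\mathcal K.$$
We may thus assume $S=e^{-x}$, and also $V(0)=1$.

Put $m=\sum\mathcal N_j$ and $D=G^2T$. Then $(\mathsf E+\kappa)u=m$ and $(\mathsf E+1-\eta/2)G=S+D$. Integrating these and the linearized equations gives all formulas of Section II.2, except the equation for $\eta$.

For that equation let $x\to\infty$, coefficient by coefficient. We have $x^{1-\eta/2}G\to a_0=\int_0^\infty x^{-\eta/2}(S+D)\,dx$. Also $G\Gamma=1-(G/K)(1-xK)\to1$. Equation (IV.1) and its $x$-derivative therefore give $x^{1+\eta/2}\Gamma''\to-\frac\eta2(1-\frac\eta2)/a_0$. Its second derivative reads $(x^{1+\eta/2}\Gamma'')'=-x^{\eta/2}T''$. Integrating this gives the equation for $\eta$. ∎

# Chapter V. The Divergence Theorem

We now solve the truncated equations, and determine the sign of the change caused by one more order of skeletons.

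## V.1. The truncated fixed point

Fix $\gamma$ so small that $2.1\,e^{2C_1\gamma}<2.5$. Since $2.5<e$, Stirling's formula and (II.1) give
$$\sum_{j=3}^Nj^2e^{2C_1\gamma j}\Lambda_j\le C|\lambda|^3\qquad\text{for }|\lambda|\le2.1\rho/N.\tag{V.1}$$
In (II.3) and (II.4), drop the terms with $j>N$ and multiply those with $j=N$ by a parameter $z$, $|z|<2$. Let
$$|\zeta|<2b\rho/N,\qquad\theta=M/N,$$
with a large constant $M$. Then $e^{C\theta j}\le e^{CM}$ in Proposition III.1.

At $d=4$ define the bubble $B=\mathcal N_2(1,G_0,S)$ and the functional $L(m)=-2\,\mathcal T(S,J_0m)'(0)$. We have $\langle SG_0\rangle=\int_0^1(1+\alpha)^{-2}d\alpha=\frac12$, and so $B(0)=b$.

**Proposition V.1 (Response to One Order).** *For large $M$, and then large $N$, the truncated equations have a solution which is holomorphic in $(\zeta,z)$ and satisfies the assumptions of Chapter III. It has $\lambda=\zeta/b+O(\zeta^2)$. Uniformly as $N\to\infty$,*
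$$\zeta\,\partial_z\sigma=-\frac{n+2}2\,\mathcal N_N(0)+o(\Lambda_N),\qquad\partial_z\eta=L(\mathcal N_N)-\frac{2L(B)}b\,\mathcal N_N(0)+o(\Lambda_N).\tag{V.2}$$
*For $\zeta>0$ and $0\le z\le1$ the solution is real, and $m,D$ are positive. Its Taylor series is determined by the truncated equations. Each coefficient equals that of Proposition IV.1 once $N$ is large enough.*

*Proof.* Take as unknowns $X=(X_1,X_2)$, where
$$X_1=(\hat m,V)=(m/\zeta^2,V),\qquad X_2=(D/\zeta,\ \eta/\zeta^2,\ \sigma/\zeta,\ w/\zeta^2).$$
The *strong* norm uses $\|\cdot\|_*$ for $m$ and $\|\cdot\|_\theta$ for $V,w$. The *weak* norm uses $\|\cdot\|_\gamma$ for all three. Both use $\|\cdot\|_{\mathcal D}$ for $D$.

Let $\mathcal N$ be the truncated sum. Replace $m=\mathcal N$ by the equivalent equation $m=(m(0)/\mathcal N(0))^2\mathcal N$, and multiply the equation for $\eta$ by $2/(1-\eta/2)$. The system becomes $X=\Phi(X)$.

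At $\zeta=0$ we obtain a triangular map $\Phi_0$. Its first block is the constant $(B/b^2,1)$. Its second block is a polynomial in $X_1$ alone, whose first three entries are
$$\tfrac{n+2}2\hat m(0)G_0^2,\qquad L(\hat m),\qquad(n+2)\hat m(0)\langle SG_0V\rangle .$$
Give $X_2$ a small weight in both norms. Then $\Phi_0$ has Lipschitz constant at most $1/4$ on a small strong ball about its fixed point $X_0$. Choose the radius independent of $M,N$, and so small that $|\lambda|\le2.1\rho/N$. On this ball,
$$\|\Phi-\Phi_0\|_{\rm strong}\le\frac CM+\frac{C_M}N,\qquad\|\Phi-\Phi_0\|_{\rm weak}\le C_M|\zeta|.$$
Indeed the terms with $j\ge3$ are $O(\zeta)$, by Proposition III.1 and (V.1). By Lemma I.3(a), $J_\kappa m/\zeta$ and $J_\sigma W$ are $O(1/M)$ in $\|\cdot\|_\theta$ and $O(\zeta)$ in $\|\cdot\|_\gamma$. The terms containing $w$ have an extra factor $\zeta$. What remains depends holomorphically on $d,\eta,\kappa,\sigma,D$ in a fixed neighbourhood, and so changes by $O(\zeta)$.

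On the ball of half the radius, the derivative of $\Phi-\Phi_0$ also has weak operator norm $O(\zeta)$. In the directions $m,V,w$ this follows in the same way, by multilinearity and the replacements in Proposition III.1. In the other directions it is Cauchy's estimate.

By Cauchy's estimate in the strong norm, $\Phi$ is a contraction of this half ball. Its fixed point is holomorphic in $(\zeta,z)$, and $X-X_0=O(\zeta)$ weakly. For $\zeta>0$ we have $\kappa>0$ and $u=\int_0^1\tau^{\kappa-1}m_\tau\,d\tau$. So for $0\le z\le1$, iteration from $X_0$ preserves reality and the positivity of $m$ and $D$.

At the fixed point, $\partial_z\Phi$ has two nonzero components. Its $m$-component is $\zeta^{-2}(\mathcal N_N-2\mathcal N_N(0)\,m/m(0))$. Its $w$-component is $O(|\zeta|^{-2}N^{5/6}\Lambda_N)$, by Proposition III.1(a),(c). So $\partial_zX$ has at most the latter size in the weak norm. Replacing the derivative of $\Phi$ by that of $\Phi_0$ in the equation for $\partial_zX$ thus causes an error $O(|\zeta|^{-2}N^{-1/6}\Lambda_N)$. The first block gives
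$$\partial_zm=\mathcal N_N-2\mathcal N_N(0)B/b+o(\Lambda_N),\qquad\zeta^2\partial_zV=o(\Lambda_N),$$
and the second block gives (V.2).

Finally, because $\Phi_0$ is triangular, the equation $X=\Phi(X)$ determines the coefficients of a formal solution recursively. Skeletons with $j$ vertices enter from order $\zeta^{j-2}$ on. ∎

## V.2. Two inequalities

In this section $\zeta>0$ and $0\le z\le1$. Then $\mathcal N_N$ is an integral with positive weights. Each vertex or unmarked line $i$ has a scale $\tau_i\in(0,1]$ with density $\tau_i^{c_i-1}$, where $c_v=\kappa$ and $c_l=1-\eta/2$. It also has a real form $Q_i$, drawn from the measure of $m$ or of $S+D$. It contributes $\tau_iQ_i$ to the exponent.

**Lemma V.2 (Lower Bound).** $\mathcal N_N(0)\ge c\Lambda_N$.

*Proof.* Drop $D$, and restrict each $\tau_v$ to $(0,h_v]$. The vertex then has mass $\lambda h_v^\kappa$, and $\tau_v|Q_v|/h_v$ has mean $O(\kappa)$. The forms of the vertices raise the logarithm of the determinant by at most $C\sum\tau_v|Q_v|/h_v$. By Jensen's inequality they cost a factor of at least $e^{-CN\kappa}\ge c$.

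The marked line multiplies the determinant by at most $1+R$. For four fifths of the labellings of the legs it closes no strand, so no vanishing factor $n$ arises there. Lemma II.2(c) now gives
$$\mathcal N_N(0)\ge c\Lambda_N\,\mathbb E\big[e^{-C\zeta\Omega}(1+R)^{-3}\big].$$
Jensen's inequality and Lemma II.2(b),(d) finish the proof. ∎

This fixes the sign of $\partial_z\sigma$. For $\partial_z\eta$ the two terms in (V.2) have opposite signs, and we need an explicit constant.

**Lemma V.3 (Comparison with the Sunset).** *We have $L(B)=\frac{n+2}2$ and $L(\mathcal N_N)\le\big(\frac{n+2}6+o(1)\big)\mathcal N_N(0)$.*

*Proof.* Let $Q(p,-p,q,-q)=Q_{11}p^2+2Q_{12}\,p\cdot q+Q_{22}q^2$ be real. Substituting $t=1/\tau$ in $J_0$, the contribution of $e^{-Q}$ to $L$ is its index factor times
$$\varrho=\int_1^\infty\frac{R_{12}(t)\,dt}{(t+Q_{22})^2},\qquad R_{12}(t)=Q_{11}-\frac{Q_{12}^2}{t+Q_{22}} .$$
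Here $R_{12}(t)$ is the least energy of a unit flow from leg 1 to leg 2, after legs 3 and 4 have been joined by a line $f$ of resistance $t$.

The two crossed bubbles have $Q=a(p\pm q)^2$, with measure $da$ on $(0,\frac12)$ and total index factor $6(n+2)$. For them $\varrho=\frac12(1-(1+a)^{-2})$, whose integral is $\frac1{12}$. The third bubble has $\varrho=0$. This gives $L(B)$.

For $\mathcal N_N$ the total mass, with index factors, is $(n+2)\mathcal N_N(0)$. Write $\mathbf E$ for the normalized average. We have to show $\mathbf E\varrho\le\frac16+o(1)$.

*Integration by parts.* Let $e$ be the marked line, and put $\tau_e=1$, $\tau_f=t$. Let $\Delta_0$ and $\Delta=(t+Q_{22})\Delta_0$ be the determinants without and with $f$. Put $\pi_i=\tau_i\partial_{\tau_i}\log\Delta$, and define $\pi_i^0$ likewise from $\Delta_0$. These numbers lie in $[0,1]$ for lines and in $[0,3]$ for vertices. Their sums are the loop numbers, $N$ and $N-1$.

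Keep the $Q_i$ fixed. Consider the density $\prod_{i\ne e,f}\tau_i^{c_i-1}\,\Delta_0^{-\zeta}\Delta^{-2}$ and the vector field $\sum_{i\ne e}(\tau_i^2-\tau_i)\partial_{\tau_i}$. The only boundary term comes from $t=\infty$. Hence
$$\mathbf E\int_1^\infty\frac{\mathrm{Div}\;dt}{(t+Q_{22})^2}=1,\tag{V.3}$$
$$\mathrm{Div}=\sum_{i\ne e,f}\big[(c_i+1)\tau_i-c_i-(\tau_i-1)(2\pi_i+\zeta\pi_i^0)\big]+2t-1-2(t-1)\pi_f .$$
Since $\sum c_i=2N-3+N\zeta+\frac32\eta$, the terms without a factor $\tau_i$ or $t$ add up to $2(1-\pi_e)+O(\zeta)$. Therefore
$$\mathrm{Div}\ge2\sum_{\text{all lines}}\tau_l(1-\pi_l)-C\mathcal E,$$
$$\mathcal E=\zeta+\zeta\sum_{l\ne e,f}\tau_l+{\sum_l}'\tau_lQ_l+\sum_v\tau_v(1+|Q_v|).$$
The primed sum runs over the lines drawn from $D$. All other lines have $Q_l=1$.

*Three paths.* Set the forms of the vertices to zero. This gives an electrical network with resistances $\alpha_l=\tau_lQ_l$. Its unit current is at most one on each line, so $R_{12}$ has decreased by at most $C\sum\tau_v|Q_v|$. Each $\pi_l$ has increased. Hence the effective resistance between the ends of $l$ is at most $\alpha_l(1-\pi_l)$, with the original $\pi_l$.

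A cut separating leg 1 from leg 2 has an odd number of lines, and the graph has no bridge. By Menger's theorem there are three line-disjoint paths between the two legs, unless they share a vertex. The triangle inequality along these paths gives
$$R_{12}\le\tfrac13\sum_l\alpha_l(1-\pi_l)+C\sum_v\tau_v|Q_v|\le\tfrac16\mathrm{Div}+C\mathcal E .$$
By (V.3), $\mathbf E\varrho\le\frac16+C\,\mathbf E\mathcal E$.

*The error.* Apply Proposition III.1(c) to $F=\int_0^1\tau^{1-\eta/2}(S+D)_\tau d\tau$, and normalize with Lemma V.2. This gives $\mathbf E\sum_{l\ne e,f}\tau_l\le CN^{5/6}$.

Replacing $Q_l=1$ by another value multiplies $\Delta_0$ by at least $\min(1,Q_l)$. The measure of $D$ integrates $\max(Q_l,Q_l^{-1-\zeta})$ to $O(\zeta)$, because $\|D\|\le C\zeta$ and $D(x)\le C\zeta(1+x)^{-3/2}$. So the primed sum has mean $O(\zeta N^{5/6})$.

Lastly, let $\tilde m$ be $m$ with its measure multiplied by $1+\operatorname{tr}Q$. This is a first-order differential operation in the Gram matrix, so $\|\tilde m\|_*\le C\zeta^2$ for $r=2$. Apply Proposition III.1(b), with $r=2$, to $F=\int_0^1\tau^\kappa\tilde m_\tau d\tau$. It bounds the mean of the vertex sum by $CN\zeta(\log N)^{-1/2}$. As $N\zeta$ is bounded, $\mathbf E\mathcal E\to0$. ∎

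## V.3. The Borel singularity

**Theorem V.4 (Divergence of the ε-Expansion).** *Let $n\ge0$, and let $\rho\in(0,\infty)$ be given by (II.1). Let $f=\sum f_k\varepsilon^k$ be one of the exponents*
$$\nu,\qquad2-d\nu,\qquad\tfrac\nu2(d-2+\eta),\qquad\nu(2-\eta).$$
*If $n<4$, then $f$ may also be $\eta$ or $(d+2-\eta)/(d-2+\eta)$. Then*
$$\limsup_{k\to\infty}\Big(\frac{|f_k|}{k!}\Big)^{1/k}=\frac1{(n+8)\rho},$$
*and the Borel transform of $f$ is singular at $-(n+8)\rho$. In particular $f$ diverges for every $\varepsilon\ne0$. For $n\ge4$ the Borel transform of $\eta$ still converges in the disc of radius $(n+8)\rho$.*

*Proof.* Each $f$ is a real analytic function of $(\zeta,\eta,\sigma)$ near the origin. Let $f^{(N)}(\zeta,z)$ be its value on the solution of Proposition V.1. By that proposition, $f^{(N)}(\cdot,0)$ and $f^{(N-1)}(\cdot,1)$ have the same Taylor series, and these series tend to $f$ coefficientwise. Hence, up to a convergent series,
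$$f=\sum_{N>N_0}\int_0^1\partial_zf^{(N)}\,dz .$$
Since $\lambda=\frac\zeta b(1+O(1/N))$, the number $\Lambda_N$ lies within constant factors of $A_N|\zeta/b|^N$. By (III.1) and (V.2), both $\zeta\,\partial_z\sigma$ and $\partial_z\eta$ are $O(\Lambda_N)$ on the whole disc $|\zeta|<2b\rho/N$.

For the first four exponents, $\partial f/\partial\sigma\ne0$ at the origin. So the $N$th term equals $\pm A_Nb^{-N}\zeta^{N-1}h_N(\zeta)$, with a fixed sign and uniformly bounded holomorphic $h_N$. By Lemma V.2, $h_N\ge c$ for $\zeta>0$.

For $\eta$ and $\zeta>0$, Lemma V.3 and (V.2) give
$$\partial_z\eta\le(n+2)\Big(\frac16-\frac2{n+8}+o(1)\Big)\mathcal N_N(0).$$
For $n<4$ the right-hand side is at most $-c\Lambda_N$. So for the last two exponents the $N$th term is $\pm A_Nb^{-N}\zeta^Nh_N(\zeta)$, with $h_N$ as before. For $n\ge4$ the upper bound on $|h_N|$ remains.

In every case Lemma I.4 applies with $\xi_0=b\rho$, after a shift of the index where needed. The substitution $\varepsilon=-2\zeta$ moves $\xi_0$ to $-(n+8)\rho$. ∎

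## Conclusion

The ε-expansions of the six standard critical exponents have been shown to diverge for $n=0,1,2,3$, and four of them for all $n\ge0$. Their growth is factorial, with an exponential rate determined by the convergent four-dimensional skeletons alone. In particular no renormalon lies closer to the origin than the singularity on the negative axis.

Three questions remain beyond this work. First, the value $\rho=1/3$, which would give the predicted rate $3/(n+8)$, is now a statement about the positive sums (II.1), of the kind studied in [12]. Second, to cover $\eta$ for all $n$ it would suffice to replace $1/6$ in Lemma V.3 by $o(1)$. Third, the argument gives no information on the Borel transform outside its disc of convergence, and so leaves Borel summability open.
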